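\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Construction}[Thm]{Construction}
\newtheorem{qst}[Thm]{Question}
\newtheorem{rmk}[Thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rc}{\operatorname{rc}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dl}{\operatorname{dl}}

\title[Crossed products without strict comparison]{Simple crossed products of the Cantor set by amenable groups without strict comparison}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
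We construct minimal topologically free actions of countable amenable groups on the Cantor set whose crossed products do not absorb the Jiang--Su algebra. The action can be an odometer of an elementary amenable group with two generators. Alternatively, the crossed product can be a simple twisted group $C^*$-algebra with any prescribed positive radius of comparison.
\end{abstract}

\maketitle

Let a countably infinite amenable group $G$ act on a compact metrizable space~$X$. The crossed product $C(X)\rtimes G$ is separable, unital and nuclear, and it satisfies the Universal Coefficient Theorem. It is simple exactly when the action is minimal and topologically free~\cite{AS}. In that case, the only hypothesis of the classification theorem left to check is absorption of the Jiang--Su algebra~$\cZ$. Giol and Kerr~\cite{GK} showed that this can fail when $X$ is infinite dimensional. For finite dimensional~$X$, the basic problem is whether simplicity already implies $\cZ$-stability. See~\cite{Ga} for a survey of the area.

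There is much evidence for a positive answer. Free minimal actions on finite dimensional spaces have $\cZ$-stable crossed products if $G$ has locally subexponential growth~\cite{KS} or is elementary amenable~\cite{KN}. Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin~\cite{GGGKN} took up the problem for topologically free actions, and solved it affirmatively for groups of polynomial growth. Joseph~\cite{Jo} had found topologically free odometers of amenable wreath products which are not essentially free, and therefore not almost finite. Even these examples turned out to have classifiable crossed products (\cite{GGGKN}; see also~\cite{HW}).

We show here that the answer is negative, even for the Cantor set. We give two constructions. In the first (Theorem~\ref{T_Affine}), the group is locally virtually abelian, and the radius of comparison of the crossed product is any given element of $(0,\infty]$. In the second (Theorem~\ref{T_Odometer}), the group is elementary amenable and has two generators, and $X=\varprojlim G/G_n$ for a chain of finite index subgroups with trivial intersection. For chains of normal subgroups, such crossed products are the generalized Bunce--Deddens algebras of~\cite{Or}, which are classifiable. Thus freeness cannot be weakened to topological freeness in either~\cite{KS} or~\cite{KN}. The same is true of the Phillips--Toms conjecture, which predicts that the radius of comparison is half the mean dimension (see~\cite{HP2, EN}), since our actions have mean dimension zero. Our results say nothing about free actions.

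The algebras of the first construction are also twisted group algebras $C^*(G,\sigma)$, with $G$ amenable and $\sigma$ taking the values~$\pm1$. So a simple twisted group $C^*$-algebra can fail to have strict comparison, and can even fail to have the corona factorization property. By contrast, twisted group algebras of virtually polycyclic groups have finite nuclear dimension~\cite{EW}. Our algebras moreover have more than one tracial state, so simplicity does not imply the unique trace property in the twisted setting; the relation between these properties is the subject of~\cite{BO}. To our knowledge, no examples of these kinds were known.

The method comes from the paper of Hirshberg and Phillips~\cite{HP}. They run a direct system of Villadsen type~\cite{Vi} alongside a well behaved system, and merge the two by sending a few point evaluations from each row to the other. The limit is simple, but a Chern class obstruction survives in the part which comes from the first row. It can be detected by projections whose ranks in the two rows are chosen separately. For us, the point is that a direct system needs only \emph{one} row of Villadsen type. The other rows may be whatever the dynamics forces them to be, provided that they feed slowly enough into that one.

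Here is an outline of the first construction. The crossed product is the limit of algebras $C_n=C(X_n)\rtimes\Gamma_n$, where $X_n$ consists of the subsets of odd cardinality of a finite set~$O_n$, and $\Gamma_n$ is an extension of $\Sym(O_n)$ by a free abelian group. The orbit of singletons gives a central projection $q_n\in C_n$, and the system takes the form
\begin{equation}\label{Eq_Diagram}
\xymatrix{
q_0C_0 \ar@<.6ex>[r] \ar[r] \ar@<-.6ex>[r] \ar[dr]
 & q_1C_1 \ar@<.6ex>[r] \ar[r] \ar@<-.6ex>[r] \ar[dr]
 & q_2C_2 \ar@<.6ex>[r] \ar[r] \ar@<-.6ex>[r] \ar[dr] & \cdots \\
(1-q_0)C_0 \ar[r] \ar@{.>}[ur]
 & (1-q_1)C_1 \ar[r] \ar@{.>}[ur]
 & (1-q_2)C_2 \ar[r] \ar@{.>}[ur] & \cdots .}
\end{equation}
Although $X_n$ is finite, $q_nC_n$ has a quotient which is a matrix algebra over a torus of large dimension. This torus consists of characters of the stabilizer of a singleton. Seen in these quotients, the maps in the top row are mostly coordinate projections. The dotted arrows are a small number of point evaluations, which we realize as finite permutation representations. Together with the other arrows, they make the action minimal and topologically free. Embeddings of finite permutation groups which add a small proportion of new orbits are familiar from the theory of locally finite groups; see for example~\cite{TT}.

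The second construction produces the same coordinate projections from a single finitely generated group. The action is modelled on those of Joseph, which in turn have antecedents for free groups in~\cite{AE}. The difference is that we replace the abelian base of a wreath product by a locally solvable group, in which distant coordinates need not commute. This gives the stabilizers enough characters.

In Section~\ref{Sec_Bounds} we set up the system~(\ref{Eq_Diagram}) and compute the radius of comparison of its limit. Section~\ref{Sec_Action} treats the dynamics, and identifies the limit as a twisted group algebra. The odometer is built in Section~\ref{Sec_Odometer}. Section~\ref{Sec_Main} contains the main theorems and some questions.

\section{Bounds on the radius of comparison}\label{Sec_Bounds}

All algebras whose radius of comparison we consider are unital and nuclear, so their quasitraces are traces~\cite{Ha}. Tracial states are extended to matrix algebras without normalization. For a positive matrix $a$ over such an algebra~$C$, write $d_\tau(a)=\lim_{n}\tau(a^{1/n})$, and write $\precsim$ for Cuntz subequivalence. The \emph{radius of comparison} $\rc(C)$ of~\cite{To1} is the infimum of the numbers $\delta\geq0$ such that $a\precsim b$ whenever $d_\tau(a)+\delta<d_\tau(b)$ for all tracial states~$\tau$. On projections, $\precsim$ is Murray--von Neumann subequivalence. We denote the canonical unitaries in a crossed product by~$u_g$.

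\begin{Notation}\label{N_Bott}
Fix a rank one projection $B\in M_2(C(\T^2))$ whose range is a line bundle $L$ such that $c_1(L)$ generates $H^2(\T^2;\Z)$. Let $L^{\times k}$ be the direct sum of the pullbacks of $L$ under the $k$ coordinate projections $(\T^2)^k\to\T^2$. Its total Chern class is $\prod_{j=1}^k(1+\omega_j)$, where $\omega_j^2=0$ and $\omega_1\omega_2\cdots\omega_k\neq0$.

For commuting unitaries $v,v'\in C$, functional calculus gives a projection $B(v,v')\in M_2(C)$. If $p\in C$ is a projection which commutes with both, we abbreviate $(1_2\otimes p)B(v,v')$ to $pB(v,v')$. The diagonal entries of $B$ add up to~$1$, so every tracial state $\tau$ satisfies
\begin{equation}\label{Eq_BottTrace}
\tau(pB(v,v'))=\tau(p).
\end{equation}
\end{Notation}

Both constructions use Villadsen's obstruction~\cite{Vi}, in the following form.

\begin{Lemma}\label{L_Criterion}
Let $C$ be the closure of an increasing union of unital subalgebras~$C_m$, and let $b$ and $e$ be projections in matrix algebras over~$C_n$. Suppose that for every $m\geq n$ there are $k,r\geq1$ and a homomorphism $\theta\colon C_m\to C((\T^2)^k,M_r)$ such that the range of $\theta(b)$ contains a copy of $L^{\times k}$, and $\theta(e)$ is constant and of rank less than~$2k$. Then $[e]-[b]\notin K_0(C)_+$. If in addition $\tau(e)-\tau(b)\geq\delta$ for all tracial states $\tau$ on~$C$, then $\rc(C)\geq\delta$.
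\end{Lemma}

\begin{proof}
If $[e]-[b]$ is positive, there are $m\geq n$ and a projection $f$ over $C_m$ such that $[b]+[f]=[e]$ in $K_0(C_m)$. Applying~$\theta$, we get a vector bundle $E$ such that $L^{\times k}\oplus E$ is stably trivial and has rank less than~$2k$. Then $c(E)=\prod_{j=1}^k(1-\omega_j)$, so $c_k(E)\neq0$. This is impossible, since $E$ has rank less than~$k$. In particular $b\not\precsim e$, which gives the last statement.
\end{proof}

\begin{Construction}\label{Cn_Groups}
Fix $\rho\in(0,\infty]$. We define finite sets $O_n$, of even cardinalities~$r(n)$, by induction. Choose $O_0$ so that $r(0)\geq8$ and $\rho\,r(0)\geq2$. Given~$O_n$, proceed as follows.
\begin{enumerate}
\item\label{Cn_s}
Set $s(n)=\lfloor\rho\,r(n)\rfloor$ if $\rho<\infty$, and $s(n)=(n+1)r(n)$ if $\rho=\infty$. Set $A_n=\Z^{2s(n)}$.
\item\label{Cn_Gamma}
Let $N_n$ be the group of functions $f\colon O_n\to A_n$ with $\sum_{o}f(o)=0$. Set $\Gamma_n=N_n\rtimes\Sym(O_n)$, with product
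\[
(f,\alpha)(f',\alpha')=(f+f'\circ\alpha^{-1},\,\alpha\alpha').
\]
This group is finitely generated and virtually abelian, hence residually finite. Fix an enumeration of $\Gamma_n\setminus\{1\}$.
\item\label{Cn_X}
Let $W_n$ be the group of all subsets of~$O_n$, with symmetric difference as addition. Let $X_n\subset W_n$ consist of the subsets of odd cardinality. The group $\Gamma_n$ acts on $O_n$, $W_n$ and $X_n$ through $\Sym(O_n)$.
\item\label{Cn_P}
The earlier instances of~(\ref{Cn_Embed}) below give inclusions $\Gamma_0\subset\cdots\subset\Gamma_n$. Choose a finite quotient $P_n$ of~$\Gamma_n$, with $|P_n|\geq3$, in which the first $n$ elements of $\Gamma_i\setminus\{1\}$ have nontrivial images for every $i\leq n$.
\item\label{Cn_d}
Set $k(n+1)=|X_n|\,|P_n|$, and choose an integer
\[
d(n+1)>2^{n+2}s(n)k(n+1).
\]
\item\label{Cn_O}
Set
\[
O_{n+1}=\bigl(\{1,\ldots,d(n+1)\}\times O_n\bigr)\amalg(X_n\times P_n).
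\]
Then $r(n+1)=d(n+1)r(n)+k(n+1)$, which is even. Let $\Gamma_n$ act on $O_{n+1}$ by $g(i,o)=(i,go)$ and $g(x,h)=(gx,gh)$. Call the resulting homomorphism $\eta_n\colon\Gamma_n\to\Sym(O_{n+1})$.
\item\label{Cn_A}
By~(\ref{Cn_s}), we have $s(n+1)\geq d(n+1)s(n)$. Partition the standard basis so as to write
\[
A_{n+1}=A_n^{d(n+1)}\oplus A_{n+1}',
\]
and let $\iota_i\colon A_n\to A_{n+1}$ be the inclusion of the $i$-th copy of~$A_n$.
\item\label{Cn_Embed}
For $f\in N_n$, define $\widetilde f\in N_{n+1}$ by $\widetilde f(i,o)=\iota_i(f(o))$ and $\widetilde f(x,h)=0$. Then $(f,\alpha)\mapsto\bigl(\widetilde f,\eta_n(f,\alpha)\bigr)$ is an injective homomorphism. We use it to regard $\Gamma_n$ as a subgroup of~$\Gamma_{n+1}$.
\item\label{Cn_pi}
Let $\pi_n\colon W_{n+1}\to W_n$ be the homomorphism determined by
\[
\pi_n(\{(i,o)\})=\{o\}
\qquad\text{and}\qquad
\pi_n(\{(x,h)\})=x.
\]
It is $\Gamma_n$-equivariant, it preserves the parity of the cardinality, and it maps $X_{n+1}$ onto~$X_n$.
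\end{enumerate}
Finally, set
\[
\Gamma=\bigcup_n\Gamma_n,\qquad
W=\varprojlim_n W_n,\qquad
X=\varprojlim_n X_n,\qquad
C=C(X)\rtimes\Gamma .
\]
Here an element of $\Gamma_n$ acts on $W$ and $X$ through its action on the coordinates with index at least~$n$. The algebra $C$ is the closure of the increasing union of its subalgebras $C_n=C(X_n)\rtimes\Gamma_n$. We let $q_n\in C(X_n)$ be the characteristic function of the set of singletons. Note that $s(n)\geq2$ and $s(n)/r(n)\to\rho$.
\end{Construction}

This notation is in force until the end of Section~\ref{Sec_Action}.

\begin{Notation}\label{N_theta}
Define $\theta_n\colon C_n\to C\bigl(\widehat{A_n},M_{r(n)}\bigr)$ as follows. Identify $M_{r(n)}$ with the operators on $\ell^2(O_n)$. For $\chi\in\widehat{A_n}=(\T^2)^{s(n)}$, $\xi\in C(X_n)$ and $(f,\alpha)\in\Gamma_n$, set
\[
\theta_n(\xi)(\chi)\delta_o=\xi(\{o\})\delta_o
\qquad\text{and}\qquad
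\theta_n(u_{(f,\alpha)})(\chi)\delta_o=\chi(f(\alpha o))\delta_{\alpha o}.
\]
These formulas give a covariant representation which depends continuously on~$\chi$.
\end{Notation}

\begin{Lemma}\label{L_Diagonal}
Let $m\geq n$, and set $D=d(n+1)d(n+2)\cdots d(m)$. There are a coordinate projection $\chi\mapsto(\chi_1,\ldots,\chi_D)$ from $\widehat{A_m}$ onto $\bigl(\widehat{A_n}\bigr)^D$ and a representation $\lambda$ of~$C_n$, not depending on~$\chi$, such that
\[
\theta_m(c)(\chi)=\diag\bigl(\theta_n(c)(\chi_1),\ldots,\theta_n(c)(\chi_D),\lambda(c)\bigr)
\]
for all $c\in C_n$. The dimension of $\lambda$ is
\begin{equation}\label{Eq_Small}
r(m)-Dr(n)<\frac{D}{2s(n)}.
\end{equation}
\end{Lemma}

\begin{proof}
Suppose first that $m=n+1$. By parts (\ref{Cn_Embed}) and~(\ref{Cn_pi}) of Construction~\ref{Cn_Groups}, the subspace $\ell^2(\{i\}\times O_n)$ is invariant under~$C_n$, and $c$ acts on it as $\theta_n(c)(\chi\circ\iota_i)$. The functions $\widetilde f$ vanish on $X_n\times P_n$, so the action on $\ell^2(X_n\times P_n)$ does not depend on~$\chi$. The formula for general $m$ follows by induction.

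The sequence $s$ is nondecreasing, so parts (\ref{Cn_d}) and~(\ref{Cn_O}) give
\[
\frac{r(m)}{D}-r(n)=\sum_{j=n+1}^m\frac{k(j)}{d(n+1)\cdots d(j)}
<\sum_{j=1}^\infty\frac{1}{2^{j+1}s(n)}=\frac{1}{2s(n)}.\qedhere
\]
\end{proof}

The lower bound requires a gap in trace for all tracial states, including those which are concentrated on the bottom row of~(\ref{Eq_Diagram}). Following~\cite{HP}, we get one by giving the larger projection a large rank in that row. By~(\ref{Eq_Small}), little of this extra rank ever reaches the top row.

\begin{Lemma}\label{L_Lower}
We have $\rc(C)\geq\rho$. Moreover, $K_0(C)$ has an element which is not positive, but on which every tracial state is strictly positive.
\end{Lemma}

\begin{proof}
Fix~$n$, and abbreviate $s=s(n)$ and $r=r(n)$. Choose distinct $o,o'\in O_n$, and let $p\in C(X_n)$ be the characteristic function of the point~$\{o\}$. For $j=1,\ldots,2s$, let $f_j\in N_n$ be the function supported on $\{o,o'\}$ whose value at $o$ is the $j$-th basis vector of~$A_n$. Set $v_j=u_{(f_j,1)}$. These unitaries commute with each other, and they commute with $p$ because $N_n$ acts trivially on~$X_n$. Define
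\[
b=\bigoplus_{j=1}^{s}pB(v_{2j-1},v_{2j})
\qquad\text{and}\qquad
e=\bigoplus_{j=1}^{2s-1}(p+1-q_n).
\]
Let $\tau$ be a tracial state on~$C$. Since $\Gamma_n$ is transitive on the singletons, $\tau(p)=\tau(q_n)/r$. By~(\ref{Eq_BottTrace}),
\[
\tau(e)-\tau(b)=\frac{s-1}{r}\,\tau(q_n)+(2s-1)(1-\tau(q_n))\geq\frac{s-1}{r}>0.
\]

The range of $\theta_n(b)$ is $L^{\times s}$, and $\theta_n(p+1-q_n)$ is constant of rank one. Let $m\geq n$, let $D$ be as in Lemma~\ref{L_Diagonal}, and restrict to the subtorus $\bigl(\widehat{A_n}\bigr)^D=(\T^2)^{sD}$ of~$\widehat{A_m}$. The range of $\theta_m(b)$ then contains $L^{\times sD}$. The projection $\theta_m(e)$ is constant, and by~(\ref{Eq_Small}) its rank is at most
\[
(2s-1)\Bigl(D+\frac{D}{2s}\Bigr)<2sD.
\]
Lemma~\ref{L_Criterion} shows that $[e]-[b]$ is not positive, and that $\rc(C)\geq(s(n)-1)/r(n)$. Let $n\to\infty$.
\end{proof}

The torus $\widehat{N_n}$ has dimension $2s(n)(r(n)-1)$, which is far too large to give the matching upper bound directly. The next lemma shows that most of this dimension occurs only in large representations.

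\begin{Lemma}\label{L_Orbits}
Let $\ell\geq1$. The points of $\widehat{N_n}$ whose $\Sym(O_n)$-orbits have at most $\ell$ elements lie in a finite union of subtori of dimension at most $2s(n)\ell/r(n)$.
\end{Lemma}

\begin{proof}
Write $r=r(n)$, and recall that $r\geq8$. The group $\widehat{N_n}$ is the group of functions $\chi\colon O_n\to\widehat{A_n}$, modulo the constant functions. The classes of functions taking at most $j$ values form a finite union of subtori of dimension at most $2s(n)(j-1)$. So it suffices to show that, if $\chi$ takes exactly $j\geq2$ values, then the orbit of its class has at least $r(j-1)$ elements.

The size of the orbit of the function $\chi$ is a multinomial coefficient with $j$ nonzero parts, and is therefore at least $r(r-1)\cdots(r-j+2)$. If two functions in this orbit differ by a constant, then translation by that constant preserves the range of~$\chi$. There are at most $j$ such constants. Hence passing to classes divides the size of the orbit by at most~$j$.

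For $j=3$ and $j=4$, we now use $r(r-1)/3\geq2r$ and $r(r-1)(r-2)/4\geq3r$. For $5\leq j\leq r$, we use
\[
\frac{r(r-1)(r-2)(r-3)}{j}\geq(r-1)(r-2)(r-3)\geq r(r-1)\geq r(j-1).
\]
Finally, let $j=2$. If the two level sets of $\chi$ have different sizes, no nontrivial constant can occur, and the orbit of the class has at least $r$ elements. Otherwise it has at least $\frac12\binom{r}{r/2}\geq r$ elements.
\end{proof}

We use two known estimates. First, suppose that $E$ is a separable recursive subhomogeneous algebra. That is, $E$ is obtained by successive unital pullbacks along restriction maps $C(Y_i,M_{\ell_i})\to C(Y_i^{(0)},M_{\ell_i})$, for finitely many compact metric spaces $Y_i$ and closed, possibly empty, subsets~$Y_i^{(0)}$. By \cite[Theorem~5.1]{To2},
\begin{equation}\label{Eq_Toms}
\rc(E)\leq\max_i\frac{\dim(Y_i)}{2\ell_i}.
\end{equation}
Second, $\rc\bigl(\varinjlim E_n\bigr)\leq\liminf_n\rc(E_n)$ for a unital direct system of such algebras. This follows from Propositions 3.2.3 and~3.2.4 of~\cite{BRTTW}, because all quotients of the algebras involved are stably finite.

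\begin{Lemma}\label{L_Upper}
We have $\rc(C)\leq\rho$.
\end{Lemma}

\begin{proof}
It is enough to show that $C_n$ is recursive subhomogeneous, with $\rc(C_n)\leq s(n)/r(n)$. Set $S=\Sym(O_n)$ and $Y=X_n\times\widehat{N_n}$. Since $N_n$ acts trivially on~$X_n$, we have $C_n\cong C(Y)\rtimes S$. The finite group $S$ acts smoothly on the compact manifold~$Y$, so $Y$ is a finite $S$-CW complex~\cite{Il}. Consider a cell $S/H\times\Delta^i$, where $\Delta^i$ is a simplex with trivial action. Its interior points have orbits of size $[S:H]$, so Lemma~\ref{L_Orbits} gives
\[
i\leq\frac{2s(n)[S:H]}{r(n)}.
\]
Attaching this cell corresponds, on crossed products, to a pullback along restriction to $\partial\Delta^i$ in the algebra
\[
C(S/H\times\Delta^i)\rtimes S\cong C(\Delta^i)\otimes M_{[S:H]}\otimes C^*(H).
\]
This is a direct sum of algebras $C(\Delta^i,M_\ell)$ with $\ell\geq[S:H]$. Attaching the summands one at a time, we get a recursive subhomogeneous decomposition of~$C_n$. Now apply~(\ref{Eq_Toms}).
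\end{proof}

When $\rho=\infty$, comparison fails in a stronger sense. Recall that $C$ has the \emph{corona factorization property} if every full projection in the multiplier algebra $M(C\otimes\mathcal K)$ is properly infinite.

\begin{Prop}\label{P_CFP}
If $\rho=\infty$, then $C$ does not have the corona factorization property.
\end{Prop}

\begin{proof}
For $n\geq1$, the group $A_n'$ of Construction~\ref{Cn_Groups}(\ref{Cn_A}) has rank at least $2r(n)$. So we can choose $f_n,f_n'\in N_n$ whose values, at all but one point of~$O_n$, are $2(r(n)-1)$ distinct basis vectors of~$A_n'$. Set $b_n=B(u_{(f_n,1)},u_{(f_n',1)})$. The bundle $L\oplus L$ over $\T^2$ has a nowhere vanishing section, so $1\precsim b_n\oplus b_n$. Therefore $\bigoplus_{n=1}^\infty b_n$ is a full projection in $M(C\otimes\mathcal K)$. Suppose that it is properly infinite. Then it dominates a copy of~$1_C$. It follows that, for some~$m$, we have $1\precsim b_1\oplus\cdots\oplus b_m$ over~$C_m$.

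For $1\leq n\leq m$, apply Lemma~\ref{L_Diagonal}, writing $D_n$ for~$D$. On $D_n(r(n)-1)$ of the coordinate lines of $\ell^2(O_m)$, the projection $\theta_m(b_n)$ gives a pullback of $L$ along a pair of coordinates of~$\widehat{A_m}$. All of these pairs are disjoint, for different $n$ as well, because the basis vectors were taken from~$A_n'$. By~(\ref{Eq_Small}), the number of remaining coordinate lines is
\[
r(m)-D_n(r(n)-1)<2D_n\leq\frac{2r(m)}{r(n)}.
\]
So, over a suitable subtorus $(\T^2)^k$, the range of $\theta_m(b_1\oplus\cdots\oplus b_m)$ is contained in the direct sum of $L^{\times k}$ and a trivial bundle of rank at most $4r(m)\sum_{n\geq1}r(n)^{-1}$. This number is less than $r(m)$, since $r(n)\geq2^{n+3}$. The direct sum contains a trivial bundle of rank~$r(m)$, coming from $\theta_m(1)$. The complement of that bundle has rank less than~$k$, and has the same Chern classes as~$L^{\times k}$. This contradicts $c_k(L^{\times k})\neq0$.
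\end{proof}

\section{The action and the tracial states}\label{Sec_Action}

The set $X$ is a coset of the subgroup $V\subset W$ consisting of the sequences of sets of even cardinality. Since $V$ is an infinite metrizable profinite group, $X$ is a Cantor set. The first lemma says that every row of the direct system receives a contribution from every row at the previous level.

\begin{Lemma}\label{L_Minimal}
The map $\pi_n$ sends every $\Gamma_{n+1}$-orbit in $X_{n+1}$ onto~$X_n$. Consequently, the action of $\Gamma$ on $X$ is minimal.
\end{Lemma}

\begin{proof}
Write $r=r(n+1)$. An orbit consists of all subsets of $O_{n+1}$ of some odd cardinality~$j$. Set $T=X_n\times\{1\}\subset O_{n+1}$, and note that $|T|\leq r/2$.

Suppose that $j\leq r/2$. Choose a set $E$ with $j-1$ elements which is disjoint from~$T$. Then $\pi_n(E\cup\{(x,1)\})=\pi_n(E)+x$. Since $\pi_n(E)$ has even cardinality, this runs through all of $X_n$ as $x$ does.

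Suppose that $j>r/2$. Then $r-j$ is odd, because $r$ is even. We have $\pi_n(E)=\pi_n(O_{n+1})+\pi_n(O_{n+1}\setminus E)$ for every~$E$, and $\pi_n(O_{n+1})$ has even cardinality. So this case follows from the previous one.

Thus the orbit of any point of $X$ maps onto $X_n$ for every~$n$, and is dense.
\end{proof}

\begin{Lemma}\label{L_TopFree}
The action of $\Gamma$ on $X$ is topologically free.
\end{Lemma}

\begin{proof}
Let $g\in\Gamma\setminus\{1\}$. For all large~$n$, we have $g\in\Gamma_n$ and the image $\bar g$ of $g$ in $P_n$ is nontrivial. Fix such an~$n$, and let $x\in X_n$. It suffices to find a point of $\pi_n^{-1}(x)\subset X_{n+1}$ which is moved by~$g$. The singleton $\{(x,1)\}$ is such a point, since $g$ sends it to $\{(gx,\bar g)\}$.
\end{proof}

Let $\mu_0$ be the unique probability measure on $X$ which is invariant under translation by~$V$. The group $\Gamma$ acts on $W$ by automorphisms which preserve~$V$, so $\mu_0$ is $\Gamma$-invariant. Composing $\mu_0$ with the canonical conditional expectation gives a faithful tracial state $\tau_0$ on~$C$.

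\begin{Lemma}\label{L_Twisted}
There are a countable locally virtually abelian group $G$ and a $2$-cocycle $\sigma\colon G\times G\to\{1,-1\}$ such that $C\cong C^*(G,\sigma)$.
\end{Lemma}

\begin{proof}
Set $\widetilde G=\widehat W\rtimes\Gamma$. This is the increasing union of the virtually abelian groups $\widehat{W_n}\rtimes\Gamma_n$. The nontrivial character $z$ of $W/V$ is a central element of $\widetilde G$ of order two. Set $G=\widetilde G/\{1,z\}$.

The formula $w(\xi,g)=(\xi|_X)u_g$ defines a homomorphism from $\widetilde G$ to the unitary group of~$C$, with $w(z)=-1$. Its range spans a dense subspace of~$C$. A character of $W$ other than $1$ and $z$ is nontrivial on~$V$, and so has integral zero with respect to~$\mu_0$. Therefore $\tau_0\circ w$ vanishes outside $\{1,z\}$.

Choose a section $G\to\widetilde G$ which preserves the identity, and compose it with~$w$. We get unitaries $w_g$, for $g\in G$, such that $w_gw_h=\sigma(g,h)w_{gh}$ for a cocycle $\sigma$ with values~$\pm1$. They form an orthonormal basis of $L^2(C,\tau_0)$. The faithful representation of $C$ on this space identifies $C$ with the reduced twisted group algebra. This agrees with the full one, since $G$ is amenable.
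\end{proof}

The trace $\tau_0$ is concentrated mainly on the bottom row of~(\ref{Eq_Diagram}). The top row gives another one.

\begin{Lemma}\label{L_Traces}
The algebra $C$ has a tracial state different from~$\tau_0$.
\end{Lemma}

\begin{proof}
We have $\tau_0(q_0)=r(0)/2^{r(0)-1}\leq1/16$. For each~$m$, evaluate $\theta_m$ at the trivial character and compose with the normalized trace. Extend the resulting tracial state of $C_m$ to a state $\varphi_m$ of~$C$. Lemma~\ref{L_Diagonal}, with $n=0$, gives
\[
\varphi_m(q_0)\geq\frac{Dr(0)}{r(m)}\geq\frac{r(0)}{r(0)+1}\geq\frac89.
\]
Any weak* limit point $\tau$ of this sequence is a tracial state with $\tau(q_0)\geq8/9$.
\end{proof}

\section{An odometer of a finitely generated group}\label{Sec_Odometer}

From the previous sections we now keep only Notation~\ref{N_Bott} and Lemma~\ref{L_Criterion}.

In the free group $\langle a,t\rangle$, set $a_j=t^{-j}at^j$ for $j\in\Z$. These elements freely generate a normal subgroup~$F$, with quotient~$\Z$. An \emph{interval} means a finite set of consecutive integers. For an interval~$I$, let $F_I$ be the subgroup generated by $\{a_j\mid j\in I\}$. We write $\dl$ for the derived length of a group.

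\begin{Def}\label{D_Group}
A homomorphism $\beta$ from $F$ to a finite group is \emph{admissible} if $\dl(\beta(F_I))\leq|I|-1$ for every interval $I$ with $|I|\geq2$. Let $R$ be the intersection of the kernels of all admissible homomorphisms. It is invariant under the shift of the generators, and hence normal in $\langle a,t\rangle$. Set $G=\langle a,t\rangle/R$.
\end{Def}

For $|I|\geq2$, the image of $F_I$ in $G$ has derived length at most $|I|-1$. Thus $a_0$ and $a_1$ commute in~$G$, and $G$ is an extension of $\Z$ by the locally solvable group $F/R$. In particular, $G$ is elementary amenable. Homomorphisms to finite abelian groups are admissible, so $F/R$ is infinite.

\begin{Construction}\label{Cn_Odometer}
Fix $\ep\in\bigl(0,\frac12\bigr)$, and list the elements of $F\setminus R$ as $w_1,w_2,\ldots$.
\begin{enumerate}
\item
For $n\geq1$, choose an interval $J_n=[-k_n,k_n]$, with $k_n\geq1$, such that $w_n\in F_{J_n}$. Choose an admissible $\beta_n$ with $\beta_n(w_n)\neq1$. Redefining $\beta_n(a_j)$ to be $1$ for $j\notin J_n$ preserves both properties, and we assume that this has been done. Set $Q_n=\beta_n(F)$. Then $\dl(Q_n)\leq2k_n$.
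\item
Choose distinct odd primes $p_n$ such that
\[
\sum_{n=1}^\infty\frac{2k_n+4}{p_n}<\ep.
\]
In particular, $p_n>4k_n$. The translates of $J_n$ by multiples of $p_n$ are called \emph{$n$-blocks}. An integer is \emph{$n$-quiet} if its distance from every $n$-block is at least~$2$.
\item
For $y\in\Z$, define $\beta_{n,y}\colon F\to Q_n$ by
\[
\beta_{n,y}(a_j)=
\begin{cases}
\beta_n(a_i)&\text{if $y+j\equiv i\pmod{p_n}$ with $i\in J_n$,}\\
1&\text{if $y+j$ is in no $n$-block.}
\end{cases}
\]
\item
For $n\geq0$, set
\[
Y_n=\bigl(\Z/2p_1\cdots p_n\Z\bigr)\times Q_1\times\cdots\times Q_n.
\]
Let $\langle a,t\rangle$ act on $Y_n$ by
\begin{align*}
t(y,h_1,\ldots,h_n)&=(y+1,h_1,\ldots,h_n),\\
a(y,h_1,\ldots,h_n)&=\bigl(y,\beta_{1,y}(a_0)h_1,\ldots,\beta_{n,y}(a_0)h_n\bigr).
\end{align*}
Then $F$ preserves the first coordinate. On the fiber over~$y$, it acts by left translation through the homomorphism $(\beta_{1,y},\ldots,\beta_{n,y})$.
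\item
A point of $Y_n$ is \emph{quiet} if its first coordinate is $i$-quiet for $i=1,\ldots,n$. Quiet points are fixed by~$a$.
\item
Set $Y=\varprojlim_nY_n$, using the obvious equivariant surjections. This is a Cantor set.
\end{enumerate}
\end{Construction}

The second estimate in the next lemma leaves room for one more abelian extension at quiet points.

\begin{Lemma}\label{L_Derived}
Let $n\geq1$, let $y\in\Z$, and let $I$ be an interval with $|I|\geq2$. Then $\dl(\beta_{n,y}(F_I))\leq|I|-1$. If $y+I$ contains an $n$-quiet integer, then $\dl(\beta_{n,y}(F_I))\leq|I|-2$.
\end{Lemma}

\begin{proof}
If $y+I$ meets no $n$-block, the group is trivial. If it meets at least two, then $|I|\geq p_n-2k_n+1\geq2k_n+2$, and both estimates follow from $\dl(Q_n)\leq2k_n$.

Suppose that $y+I$ meets exactly one $n$-block, in $\ell$ points. The group is then $\beta_n(F_J)$ for an interval $J$ with $\ell$ elements. So its derived length is at most $\max(1,\ell-1)\leq|I|-1$. If $y+I$ contains an $n$-quiet integer, then it has at least two points outside the block. In this case the derived length is at most $\ell\leq|I|-2$.
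\end{proof}

\begin{Lemma}\label{L_Phases}
Let $z\colon Y_n\to\T$ be a function which is equal to $1$ at all points which are not quiet. Then the formulas
\[
\psi_z(t)\delta_x=\delta_{tx}
\qquad\text{and}\qquad
\psi_z(a)\delta_x=z(x)\delta_{ax}
\]
define a unitary representation of $G$ on $\ell^2(Y_n)$. In particular, the actions of $\langle a,t\rangle$ on $Y_n$ and $Y$ factor through~$G$.
\end{Lemma}

\begin{proof}
The formulas define a representation of $\langle a,t\rangle$, and we must show that it is trivial on~$R$. By continuity in~$z$, we may assume that the values of $z$ are roots of unity. The range of $\psi_z$ is then finite. We have
\[
\psi_z(a_j)\delta_x=z(t^jx)\delta_{a_jx}.
\]
Fix $y\in\Z$, and let $\beta$ be the representation of $F$ on the span of the fiber over~$y$. It suffices to show that $\beta$ is admissible.

Let $I$ be an interval with $|I|\geq2$. The group $\beta(F_I)$ consists of monomial matrices, and the corresponding group of permutations embeds in $\prod_{i=1}^n\beta_{i,y}(F_I)$. Suppose first that no element of $y+I$ is $i$-quiet for all $i\leq n$. Then $\beta(F_I)$ consists of permutation matrices, and the first estimate of Lemma~\ref{L_Derived} gives $\dl(\beta(F_I))\leq|I|-1$. Otherwise, the second estimate shows that the group of permutations has derived length at most $|I|-2$. The diagonal matrices form an abelian group, so again $\dl(\beta(F_I))\leq|I|-1$.

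For the last statement, take $z=1$.
\end{proof}

\begin{Lemma}\label{L_Transitive}
The group $G$ acts transitively on each~$Y_n$. The stabilizers $G_n$ of the points $(0,1,\ldots,1)\in Y_n$ form a decreasing chain with trivial intersection.
\end{Lemma}

\begin{proof}
The powers of $t$ change the first coordinate arbitrarily, and fix the others. Let $1\leq i\leq n$ and $j\in J_i$. By the Chinese Remainder Theorem, there is $y$ with $y\equiv j\pmod{p_i}$ which is $l$-quiet for all other $l\in\{1,\ldots,n\}$. On the fiber over~$y$, the element $a$ multiplies $h_i$ by $\beta_i(a_j)$ and fixes the other coordinates. Since these elements generate~$Q_i$, the action is transitive.

Suppose that $t^mw$, with $w\in F$, represents an element of $\bigcap_nG_n$. Then every $p_n$ divides~$m$, so $m=0$. If $w\notin R$, then $w=w_n$ for some~$n$. But $\beta_{n,0}(w_n)=\beta_n(w_n)\neq1$, so $w_n$ moves the point $(0,1,\ldots,1)$ of~$Y_n$. Hence $w\in R$.
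\end{proof}

Thus $Y=\varprojlim_nG/G_n$. The action is minimal, and its only invariant probability measure $\mu$ is the one which is uniform on each~$Y_n$. It is topologically free, because it has a dense orbit with trivial stabilizers.

\begin{Lemma}\label{L_OdLower}
We have $\rc(C(Y)\rtimes G)\geq\frac12-\ep$. Moreover, $K_0(C(Y)\rtimes G)$ has an element which is not positive, but on which every tracial state is strictly positive.
\end{Lemma}

\begin{proof}
We apply Lemma~\ref{L_Criterion} to the subalgebras $C(Y_m)\rtimes G$. Let $p\in C(Y_0)$ be the characteristic function of the set of points with even first coordinate. The elements $p$, $u_{a_0}$ and $u_{a_1}$ commute. Set $b=pB(u_{a_0},u_{a_1})$. Let $e\in C(Y_n)$ be any projection with $\frac12<\mu(e)<1-\ep$. Every tracial state $\tau$ restricts to $\mu$ on $C(Y)$, so~(\ref{Eq_BottTrace}) gives
\[
\tau(e)-\tau(b)=\mu(e)-\tfrac12>0.
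\]

Let $m\geq n$. Let $\Omega$ be the set of $x\in Y_m$ with even first coordinate such that $x$ and $tx$ are both quiet, and set $k=|\Omega|$. The second condition excludes exactly $2k_i+4$ residues modulo~$p_i$. Therefore
\[
2k=|Y_m|\prod_{i=1}^m\Bigl(1-\frac{2k_i+4}{p_i}\Bigr)>(1-\ep)|Y_m|.
\]
The pairs $\{x,tx\}$, for $x\in\Omega$, are disjoint. So the functions $z\colon Y_m\to\T$ which are equal to $1$ outside $\Omega\cup t\Omega$ form a torus $(\T^2)^k$. The representations $\psi_z$ of Lemma~\ref{L_Phases}, together with the action of $C(Y_m)$ by multiplication operators, define a homomorphism
\[
\theta\colon C(Y_m)\rtimes G\to C\bigl((\T^2)^k,M_{|Y_m|}\bigr).
\]
For $x\in\Omega$, we have
\[
\theta(p)(z)\delta_x=\delta_x,\qquad
\psi_z(a_0)\delta_x=z(x)\delta_x,\qquad
\psi_z(a_1)\delta_x=z(tx)\delta_x.
\]
Hence the range of $\theta(b)$ contains~$L^{\times k}$. The projection $\theta(e)$ is constant, of rank $\mu(e)|Y_m|<2k$. So $[e]-[b]$ is not positive, and the radius of comparison is at least $\mu(e)-\frac12$. Since $|Y_n|\to\infty$, we can take $\mu(e)$ arbitrarily close to $1-\ep$.
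\end{proof}

\section{The main theorems}\label{Sec_Main}

We need three general facts about a simple separable unital nuclear stably finite $C^*$-algebra $E$ of infinite dimension. If $E$ is $\cZ$-stable, then it has strict comparison, so $\rc(E)=0$~\cite{Ro}. If $E$ has finite nuclear dimension, then it is $\cZ$-stable~\cite{Wi}. If $K_0(E)$ is weakly unperforated, then an element on which all tracial states are strictly positive is positive. The last fact follows from \cite[Theorem~6.8.5]{Bl}, because every state on $K_0(E)$ comes from a tracial state~\cite{BR, Ha}.

\begin{Thm}\label{T_Affine}
Let $\rho\in(0,\infty]$. There is a minimal topologically free action of a countable locally virtually abelian group $\Gamma$ on the Cantor set $X$ such that the simple $C^*$-algebra $C=C(X)\rtimes\Gamma$ has the following properties.
\begin{enumerate}
\item\label{I_rc}
$\rc(C)=\rho$, and $K_0(C)$ is not weakly unperforated. In particular, $C$ is not $\cZ$-stable and has infinite nuclear dimension.
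\item\label{I_tw}
$C\cong C^*(G,\sigma)$ for a countable locally virtually abelian group $G$ and a $2$-cocycle $\sigma$ with values in $\{1,-1\}$.
\item\label{I_tr}
$C$ has more than one tracial state.
\item\label{I_cfp}
If $\rho=\infty$, then $C$ does not have the corona factorization property.
\end{enumerate}
\end{Thm}

\begin{proof}
Take the action of Construction~\ref{Cn_Groups}. It is minimal and topologically free by Lemmas \ref{L_Minimal} and~\ref{L_TopFree}, so $C$ is simple by~\cite{AS}. The algebra is nuclear because $\Gamma$ is amenable, and stably finite because $\tau_0$ is faithful. Part~(\ref{I_rc}) follows from Lemmas \ref{L_Lower} and~\ref{L_Upper} and the facts above. Parts (\ref{I_tw}), (\ref{I_tr}) and~(\ref{I_cfp}) are Lemma~\ref{L_Twisted}, Lemma~\ref{L_Traces} and Proposition~\ref{P_CFP}.
\end{proof}

\begin{Thm}\label{T_Odometer}
There is an elementary amenable group $G$ with two generators which has the following property. For every $\ep\in\bigl(0,\frac12\bigr)$, there is a decreasing chain of finite index subgroups $G_n\subset G$, with trivial intersection, such that the odometer $Y=\varprojlim_nG/G_n$ satisfies
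\[
\rc(C(Y)\rtimes G)\geq\tfrac12-\ep.
\]
The action is minimal, topologically free, equicontinuous and uniquely ergodic. The crossed product is simple, it is not $\cZ$-stable, and its $K_0$-group is not weakly unperforated.
\end{Thm}

\begin{proof}
Take the group of Definition~\ref{D_Group} and the chain of Lemma~\ref{L_Transitive}. An inverse limit of actions on finite sets is equicontinuous, and the other dynamical properties were noted after that lemma. The crossed product is simple by~\cite{AS}, it is nuclear, and $\mu$ gives it a faithful tracial state. The remaining statements follow from Lemma~\ref{L_OdLower} and the facts above.
\end{proof}

\begin{rmk}
Comparison of clopen sets does not detect the irregularity of these algebras. In either construction, let $U$ and $U'$ be clopen sets with $\nu(U)<\nu(U')$ for every invariant probability measure~$\nu$. At some finite level, every orbit has fewer points in $U$ than in~$U'$. (Otherwise, a limit of uniform measures on orbits would violate the hypothesis.) So $U$ can be cut into finitely many clopen pieces which have disjoint translates inside~$U'$. Thus both actions have dynamical comparison.
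\end{rmk}

The proof of Lemma~\ref{L_Phases} depends on allowing solvable subgroups of unbounded derived length.

\begin{qst}
Does every minimal topologically free action of a countable solvable group on the Cantor set have a $\cZ$-stable crossed product?
\end{qst}

In Theorem~\ref{T_Affine}, the obstruction is carried by a row which the canonical trace hardly sees.

\begin{qst}
Let $G$ be a countably infinite amenable group, and suppose that $C^*(G,\sigma)$ is simple and has a unique tracial state. Must it be $\cZ$-stable?
\end{qst}

\begin{thebibliography}{GGGKN}

\bibitem[AE]{AE}
M.~Ab\'ert and G.~Elek, \emph{Non-abelian free groups admit non-essentially free actions on rooted trees}, arXiv:0707.0970.

\bibitem[AS]{AS}
R.~J. Archbold and J.~S. Spielberg, \emph{Topologically free actions and ideals in discrete $C^*$-dynamical systems}, Proc. Edinburgh Math. Soc. \textbf{37} (1994).

\bibitem[BO]{BO}
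E.~B\'edos and T.~Omland, \emph{On reduced twisted group $C^*$-algebras that are simple and/or have a unique trace}, J. Noncommut. Geom. \textbf{12} (2018).

\bibitem[Bl]{Bl}
B.~Blackadar, \emph{$K$-theory for operator algebras}, 2nd ed., Cambridge University Press, 1998.

\bibitem[BRTTW]{BRTTW}
B.~Blackadar, L.~Robert, A.~P. Tikuisis, A.~S. Toms and W.~Winter, \emph{An algebraic approach to the radius of comparison}, Trans. Amer. Math. Soc. \textbf{364} (2012).

\bibitem[BR]{BR}
B.~Blackadar and M.~R{\o}rdam, \emph{Extending states on preordered semigroups and the existence of quasitraces on $C^*$-algebras}, J. Algebra \textbf{152} (1992).

\bibitem[EW]{EW}
C.~Eckhardt and J.~Wu, \emph{Nuclear dimension and virtually polycyclic groups}, arXiv:2408.07223.

\bibitem[EN]{EN}
G.~A. Elliott and Z.~Niu, \emph{Mean dimension and radius of comparison}, arXiv:2610.11143.

\bibitem[Ga]{Ga}
E.~Gardella, \emph{Classifiability of crossed products}, arXiv:2610.06586.

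\bibitem[GGGKN]{GGGKN}
E.~Gardella, S.~Geffen, R.~Gesing, G.~Kopsacheilis and P.~Naryshkin, \emph{Essential freeness, allostery and $\cZ$-stability of crossed products}, arXiv:2405.04343.

\bibitem[GK]{GK}
J.~Giol and D.~Kerr, \emph{Subshifts and perforation}, J. Reine Angew. Math. \textbf{639} (2010).

\bibitem[Ha]{Ha}
U.~Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014).

\bibitem[HP1]{HP}
I.~Hirshberg and N.~C. Phillips, \emph{A simple nuclear $C^*$-algebra with an internal asymmetry}, Anal. PDE \textbf{16} (2023).

\bibitem[HP2]{HP2}
I.~Hirshberg and N.~C. Phillips, \emph{Radius of comparison and mean cohomological independence dimension}, Adv. Math. \textbf{406} (2022).

\bibitem[HW]{HW}
I.~Hirshberg and J.~Wu, \emph{Long thin covers and nuclear dimension}, arXiv:2308.12524.

\bibitem[Il]{Il}
S.~Illman, \emph{Smooth equivariant triangulations of $G$-manifolds for $G$ a finite group}, Math. Ann. \textbf{233} (1978).

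\bibitem[Jo]{Jo}
M.~Joseph, \emph{Amenable wreath products with non almost finite actions of mean dimension zero}, Trans. Amer. Math. Soc. \textbf{377} (2024).

\bibitem[KN]{KN}
D.~Kerr and P.~Naryshkin, \emph{Elementary amenability and almost finiteness}, arXiv:2107.05273.

\bibitem[KS]{KS}
D.~Kerr and G.~Szab\'o, \emph{Almost finiteness and the small boundary property}, Comm. Math. Phys. \textbf{374} (2020).

\bibitem[Or]{Or}
S.~Orfanos, \emph{Generalized Bunce--Deddens algebras}, Proc. Amer. Math. Soc. \textbf{138} (2010).

\bibitem[R{\o}]{Ro}
M.~R{\o}rdam, \emph{The stable and the real rank of $\cZ$-absorbing $C^*$-algebras}, Internat. J. Math. \textbf{15} (2004).

\bibitem[TT]{TT}
S.~Thomas and R.~Tucker-Drob, \emph{Invariant random subgroups of inductive limits of finite alternating groups}, J. Algebra \textbf{503} (2018).

\bibitem[To1]{To1}
A.~S. Toms, \emph{Flat dimension growth for $C^*$-algebras}, J. Funct. Anal. \textbf{238} (2006).

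\bibitem[To2]{To2}
A.~S. Toms, \emph{Comparison theory and smooth minimal $C^*$-dynamics}, Comm. Math. Phys. \textbf{289} (2009).

\bibitem[Vi]{Vi}
J.~Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998).

\bibitem[Wi]{Wi}
W.~Winter, \emph{Nuclear dimension and $\cZ$-stability of pure $C^*$-algebras}, Invent. Math. \textbf{187} (2012).

\end{thebibliography}

\end{document}
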